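\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{eg}{Example}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Observation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\Gamma}
\newcommand{\ra}{\rightarrow}
\newcommand{\dens}[2]{\mathcal P_{#1}(#2)}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title[The density of solutions of $x^n=1$]{The density of solutions of $x^n=1$ in finite and profinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a profinite group in which the solutions of $x^n=1$ have positive Haar measure. L\'evai and Pyber conjectured that some coset of an open subgroup consists of solutions. We disprove this for every $n$ which is not squarefree. For these $n$, we show that every number in $(0,1)$ is the measure of a solution set with empty interior. Further, the proportion of solutions in a finite group can be arbitrarily close to $1$ without being equal to $1$, which answers a question of Dixon. Unless $n$ is the square of a prime, we also obtain counterexamples with two generators. In contrast, we prove the conjecture for finitely generated pro-$p$ groups when $p^2$ does not divide $n$.
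\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a finite or profinite group and let $n$ be a positive integer. If a random element of $G$ has a good chance of satisfying $x^n=1$, one expects an algebraic explanation. Must the equation hold identically on some coset of a subgroup of finite index?

To fix notation, let $\mu$ be the Haar probability measure on $G$, and set
\[
X_n(G)=\{x\in G\;|\;x^n=1\}\quad\text{and}\quad \dens nG=\mu(X_n(G)).
\]
If $G$ is finite, $\dens nG$ is the proportion of elements whose order divides $n$. The following conjecture was made in \cite{LP}, and is Problem 14.53 in the Kourovka Notebook \cite{Kou}.

\begin{conj}[L\'evai--Pyber]
If $G$ is a profinite group with $\dens nG>0$, then $X_n(G)$ contains a coset of an open subgroup of $G$.
\end{conj}

Equivalently, a solution set of positive measure should have an interior point. There is a companion question for finite groups. Dixon \cite{Dix} asked whether every word $w$ has a \emph{gap}: is there $\delta>0$ such that a finite group in which $w=1$ holds with probability greater than $1-\delta$ satisfies the law $w=1$? In this paper we show that the conjecture is false and that the answer to the question is no. Both fail already for the word $x^4$.

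The earlier evidence pointed the other way. L\'evai and Pyber proved their conjecture for $n=2$. Abdollahi and Soleimani Malekan \cite{AS} proved it for $n=3$, and reformulated the general case as a gap statement about cosets in finite groups. The word $x^2$ has a gap by a classical argument, and $x^3$ has one by work of Laffey \cite{La1,La2}. For the $2$-Engel and metabelian words see \cite{DJMN}, and for recent work on word probabilities see \cite{PV}. Mann and Martinez \cite{MM} proved that every $x^n$ has a gap among finite groups with a bounded number of generators. An equation which holds with positive probability is also known to hold on open cosets in compact $p$-adic analytic groups \cite{KOTVW}; for linear groups see \cite{LS}. To our knowledge, neither the conjecture nor the existence of a gap for $x^n$ had been decided for any $n\geq 4$. Goffer and Greenfeld \cite{GG} constructed lawless groups in which a power law holds with probability $1$, but there the probability is measured on balls or by random walks, rather than in finite quotients.

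\subsection{Prescribing the power map}
Our starting point is Dani's computation \cite{D} of the asymptotic density of finite-order elements in a virtually nilpotent group. She works one coset at a time, modulo a nilpotent normal subgroup with finite quotient $F$. If an element of $F$ acts without non-trivial fixed points, then its entire coset is torsion. The density is $m/|F|$, where $m$ is the number of such elements, and prescribed values are obtained by choosing the action and taking direct products.

We follow this plan in characteristic $p$. There an automorphism of order $p$ always has fixed vectors, so a different notion of fixed point is needed. We use a nilpotent group whose power map is a sum of monomials permuted by the finite quotient. An element which fixes no \emph{monomial} then has a coset consisting entirely of solutions. This lets us control the cosets independently of one another.

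Call a function $\phi:\F_p^d\ra\F_p$ \emph{homogeneous} if $\phi(\lambda a)=\lambda\phi(a)$ for all $\lambda\in\F_p$ and $a\in \F_p^d$. For $p=2$ this only says that $\phi(0)=0$.

\begin{thm}\label{power}
Let $n=p^k$, where $p$ is prime and $k\geq 2$. Let $d\geq 1$ and let $\phi:\F_p^d\ra\F_p$ be any homogeneous function. Then there exist a finite $p$-group $G$, a surjective homomorphism $\pi:G\ra\F_p^d$, and a central element $z$ of order $p$ such that
\begin{equation}\label{formula}
x^n=z^{\phi(\pi(x))}\quad\text{for all }x\in G.
\end{equation}
The kernel of $\pi$ is nilpotent of class at most $n/p$.
\end{thm}

In particular $\dens nG=m/p^d$, where $m$ is the number of zeros of $\phi$. This determines the spectrum of densities in finite $p$-groups.

\begin{cor}\label{finite}
Suppose $p^2$ divides $n$. The numbers $\dens nG$, for $G$ a finite $p$-group, are exactly the fractions $m/p^d$ with $1\leq m\leq p^d$ and $m\equiv 1 \pmod{p-1}$. In particular, the word $x^n$ has no gap.
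\end{cor}

For instance, every dyadic rational in $(0,1]$ is the proportion of solutions of $x^4=1$ in a finite $2$-group. So the bound on the number of generators cannot be removed from the theorem of Mann and Martinez. Passing to infinite products disproves the conjecture.

\begin{thm}\label{profinite}
Suppose $p^2$ divides $n$, and let $0<\alpha<1$.
\begin{enumerate}
\item There is a solvable pro-$p$ group $G$ such that $\dens nG=\alpha$ and $X_n(G)$ has empty interior.
\item If $p^3$ divides $n$, there is a solvable pro-$p$ group $G$ such that $\dens nG>\alpha$ and the elements of infinite order are dense in $G$.
\end{enumerate}
\end{thm}

By part (2), the conjecture cannot be rescued by asking only for an open coset of finite-order elements. Nor can it be rescued by assuming finite generation. (Generation of profinite groups is always meant topologically.)

\begin{thm}\label{twogen}
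Let $n=\ell n'$, where $p^2$ divides $n'$ and $\ell$ is a prime, possibly equal to $p$. For every $\epsilon>0$ there is a solvable profinite group $G$ with two generators, having an open normal pro-$p$ subgroup of index $\ell$, such that
\[
\dens nG>\frac{\ell-1}{\ell}-\epsilon
\]
and $X_n(G)$ has empty interior. If $p^3$ divides $n'$, then $G$ can be chosen so that its elements of infinite order are dense.
\end{thm}

Thus there is a two-generator pro-$2$ counterexample for $x^8=1$. Our last result shows that no finitely generated pro-$p$ group is a counterexample for a squarefree exponent.

\begin{thm}\label{prime}
Let $G$ be a finitely generated pro-$p$ group, and suppose $p^2$ does not divide $n$. If $\dens nG>0$, then $G$ is virtually nilpotent and $X_n(G)$ contains a coset of an open subgroup.
\end{thm}

We do not decide the conjecture for arbitrary profinite groups when $n\geq5$ is squarefree.

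Two other sources of ideas should be mentioned. Fourth powers in extensions of $2$-groups of class two, with the commutators of a permuted set of generators chosen at will, were used by Bryant \cite{Br} and Kleiman \cite{Kl} to construct varieties with no finite basis of laws. The case $n=4$ of Section \ref{cosets} adapts that device; see also \cite{Br2} for the related phenomenon of characteristic subgroups which are not fully invariant. Secondly, Malestein and Putman \cite{MP} constructed $d$-generator $p$-groups with a representation in which no element outside the Frattini subgroup has eigenvalue $1$. The exponents of their groups grow with $d$. In Proposition \ref{rare} we pass from central powers to representations as they do, but with bounded exponent.

Here is an outline. Section \ref{background} collects standard facts. Theorem \ref{power} and Corollary \ref{finite} are proved in Sections \ref{forms}--\ref{finishproof}: we realise a form as the power map of a nilpotent group in Section \ref{forms}, choose the form and evaluate it on each coset in Section \ref{cosets}, and cut out the required subgroup in Section \ref{finishproof}. Theorems \ref{profinite}, \ref{twogen} and \ref{prime} are proved in Sections \ref{arbit}, \ref{fg} and \ref{primesec}, respectively. Section \ref{examples} contains explicit examples and some questions.

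\section{Definitions and basic facts}\label{background}
Throughout, $p$ is a prime, and homomorphisms of profinite groups are continuous. General references are \cite{RZ} and \cite{DDMS}.

\subsection{Solution sets}
The set $X_n(G)$ is closed. If $G$ is a pro-$p$ group, then $X_n(G)=X_{p^k}(G)$, where $p^k$ is the largest power of $p$ dividing $n$. A surjective homomorphism of profinite groups is open and carries Haar measure to Haar measure.

\begin{obs}\label{product}
Let $G=\prod_{i\geq 1}G_i$ be a product of profinite groups. Then $X_n(G)=\prod X_n(G_i)$, so that $\dens nG=\prod\dens n{G_i}$. A basic open set restricts only finitely many coordinates. Hence $X_n(G)$ has empty interior if $X_n(G_i)\neq G_i$ for every $i$. Similarly, the elements of infinite order are dense in $G$ if every $G_i$ has such an element.
\end{obs}

\subsection{Powers in a semidirect product}
If a group $Q$ acts on a group $E$, then in $E\rtimes Q$ we have
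\begin{equation}\label{semidirect}
(e,g)^m=\left(e\,g(e)\cdots g^{m-1}(e),\,g^m\right).
\end{equation}
The next lemma is the abelian case of the fact from \cite{D} quoted in the introduction.

\begin{lem}\label{fullcoset}
Let $Q$ act on an abelian group $V$. If $g\in Q$ satisfies $g^m=1$ and fixes no non-zero element of $V$, then $(v,g)^m=1$ for every $v\in V$.
\end{lem}

\begin{proof}
The element $v+g(v)+\dots+g^{m-1}(v)$ is fixed by $g$, so it is zero.
\end{proof}

\subsection{Free groups}\label{free}
An open subgroup of index $r$ in a free profinite group of rank two is free profinite of rank $r+1$. If $t,y_1,\dots,y_r$ is a basis of a free profinite group, then the kernel of the map onto $\Z/\ell\Z$ given by $t\mapsto 1$, $y_j\mapsto 0$ has the Schreier basis
\begin{equation}\label{schreier}
\{t^\ell\}\cup\{t^my_jt^{-m}\;|\;0\leq m<\ell,\ 1\leq j\leq r\}.
\end{equation}
The maximal pro-$p$ quotient of a free profinite group of finite rank is a free pro-$p$ group. In a free pro-$p$ group of finite rank, any lift of a basis of the maximal elementary abelian quotient is a basis.

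\section{Forms as power maps}\label{forms}
The construction in this section generalises a familiar one.

\begin{eg}
The dihedral group of order $8$ is generated by involutions $b_0,b_1$ whose commutator $z$ is central. The square of $b_0^{u_0}b_1^{u_1}z^j$ is $z^{u_0u_1}$. Thus squaring is given by the quadratic form $u_0u_1$, and the symmetry of this form which exchanges the variables lifts to an automorphism of order two.
\end{eg}

\begin{notation}
Let a group $A$ act on a finite set $\Omega$, and let $M=\F_p^\Omega$ be the permutation module, with coordinates $u_\omega$ for $\omega\in\Omega$. Then $A$ permutes the formal commutative monomials in the variables $u_\omega$. We write $\nu(u)$ for the value of a monomial $\nu$ at a vector $u\in M$.
\end{notation}

\begin{lem}\label{realise}
Let $s>1$ be a power of $p$. Let $\mathcal S$ be a non-empty $A$-invariant set of monomials of degree $s$, and let $q(u)=\sum_{\nu\in\mathcal S}\nu(u)$. Then there exist a finite $p$-group $E$ of class at most $s$, an action of $A$ on $E$ by automorphisms, an equivariant surjective homomorphism $E\ra M$, written $e\mapsto\bar e$, and an $A$-fixed central element $z\in E$ of order $p$, such that $\bar z=0$ and
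\[
e^s=z^{q(\bar e)}\quad\text{for all }e\in E.
\]
\end{lem}

\begin{proof}
Let $R$ be the free associative unital $\F_p$-algebra on non-commuting letters $t_\omega$, $\omega\in\Omega$, modulo all words of length greater than $s$. Let $J$ be the ideal spanned by the non-empty words. The group $A$ acts on $R$ by permuting the letters.

For a commutative monomial $\nu$ of degree $s$, let $\Sigma_\nu\in J^s$ be the sum of the distinct words in which each $t_\omega$ occurs as often as $u_\omega$ occurs in $\nu$. These sums involve disjoint non-empty sets of words, so they are linearly independent. If $f\in J$ has linear part $\sum u_\omega t_\omega$, then since $J^{s+1}=0$,
\begin{equation}\label{sthpower}
f^s=\Big(\sum_\omega u_\omega t_\omega\Big)^s=\sum_\nu \nu(u)\,\Sigma_\nu .
\end{equation}
Define
\[
I=\Big\{\sum_\nu c_\nu\Sigma_\nu\;\Big|\;c_\nu\in\F_p,\ \sum_{\nu\in\mathcal S}c_\nu=0\Big\}.
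\]
This subspace is $A$-invariant. It is a two-sided ideal, because $J$ annihilates $J^s$ on both sides. In $R/I$, the elements $\Sigma_\nu$ with $\nu\notin\mathcal S$ vanish, and those with $\nu\in\mathcal S$ all become the same non-zero element $\Sigma$. Note that $\Sigma$ is fixed by $A$ and annihilated by $J$.

Let $E$ be the group $1+J/I$ of units of $R/I$, and let $z=1+\Sigma$. Then $E$ is a finite $p$-group, of class at most $s$ since $J^{s+1}=0$. The element $z$ is central, is fixed by $A$, and satisfies $z^j=1+j\Sigma$, so it has order $p$. Since $I\subseteq J^s\subseteq J^2$, taking the linear part defines an equivariant surjective homomorphism $E\ra J/J^2=M$ which kills $z$. Finally, $s$ is a power of the characteristic, so \eqref{sthpower} gives
\[
(1+f)^s=1+f^s=1+q(u)\Sigma=z^{q(u)}. \qedhere
\]
\end{proof}

\section{Powers in a single coset}\label{cosets}
In this section and the next, $n=p^k$ with $k\geq2$, and $s=n/p$. The hypothesis on $k$ is used precisely to ensure that $p$ divides $s$. Let $A=\F_p^d$, written additively, and let $\mathcal L$ be the set of its subgroups of order $p$. Let $A$ act on $\Omega=\mathcal L\times A$ by translation in the second factor. The coordinates on $M=\F_p^\Omega$ are now $u_{L,b}$, for $L\in\mathcal L$ and $b\in A$.

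\begin{defn}{\bf (The form $q$)}\label{theform}
For $L\in\mathcal L$ and a coset $B\in A/L$, let
\[
\nu_{L,B}=\prod_{b\in B}u_{L,b}^{\,s/p}.
\]
Let $\mathcal S$ be the set of all these monomials, and let $q$ be their sum.
\end{defn}

The monomials $\nu_{L,B}$ are distinct and have degree $s$. An element $a\in A$ sends $\nu_{L,B}$ to $\nu_{L,B+a}$, so $\mathcal S$ is invariant. Moreover, $a$ fixes $\nu_{L,B}$ if and only if $a\in L$.

Let $E$ and $z$ be given by Lemma \ref{realise}. For $L\in \mathcal L$, define an $A$-invariant linear functional on $M$ by
\[
\sigma_L(v)=\sum_{b\in A}v_{L,b}.
\]

\begin{lem}\label{cosetpower}
Let $x=(e,a)\in E\rtimes A$. If $a=0$, then $x^n=1$. If $a\neq0$, then
\[
x^n=z^{\sigma_{\gen a}(\bar e)}.
\]
\end{lem}

\begin{proof}
Put $v=\bar e$. By \eqref{semidirect}, $x^p$ lies in $E$, and its image $u\in M$ has coordinates
\[
u_{L,b}=\sum_{j=0}^{p-1}v_{L,b-ja}.
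\]
By Lemma \ref{realise}, $x^n=(x^p)^s=z^{q(u)}$. If $a=0$, then $u=pv=0$ and so $x^n=1$.

Now let $a\neq0$, and first consider a subgroup $L\neq\gen a$ in $\mathcal L$. Then $\gen a$ permutes the monomials $\nu_{L,B}$ without fixed points, so in orbits of size $p$. Since $u$ is fixed by $a$, the monomials in one orbit take the same value at $u$. Each orbit therefore contributes $0$ to $q(u)$.

It remains to consider $L=\gen a$. For every $b$ in a coset $B\in A/L$, the coordinate $u_{L,b}$ equals $v_B=\sum_{b'\in B}v_{L,b'}$. Hence $\nu_{L,B}(u)=v_B^s=v_B$, because $v_B\in\F_p$ and $s$ is a power of $p$. Summing over $B$ gives $q(u)=\sigma_{\gen a}(v)$.
\end{proof}

\section{Finishing the proof}\label{finishproof}
Lemma \ref{cosetpower} assigns a separate functional to each direction in $A$. We now pass to a subgroup on which these functionals take the values we want.

\begin{proof}[Proof of Theorem \ref{power}]
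Since $\phi$ is homogeneous, its restriction to each $L\in\mathcal L$ is linear. Extend this restriction to a linear functional $\lambda_L:A\ra\F_p$. As $\sigma_L$ is $A$-invariant, the map $(e,a)\mapsto\sigma_L(\bar e)$ is a homomorphism $E\rtimes A\ra\F_p$. Thus
\[
G=\{(e,a)\in E\rtimes A\;|\;\sigma_L(\bar e)=\lambda_L(a)\text{ for all }L\in\mathcal L\}
\]
is a subgroup. It contains $z$, which is central in $E\rtimes A$.

Let $\pi(e,a)=a$. The functionals $\sigma_L$ involve disjoint sets of coordinates, so their values can be prescribed independently. Hence $\pi:G\ra A$ is surjective. Its kernel lies in $E$, and so has class at most $s$. If $x=(e,a)\in G$ and $a\neq 0$, then
\[
\sigma_{\gen a}(\bar e)=\lambda_{\gen a}(a)=\phi(a).
\]
Since also $\phi(0)=0$, Lemma \ref{cosetpower} gives \eqref{formula}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
We may replace $n$ by the largest power of $p$ dividing it. In a finite $p$-group, group the non-trivial solutions according to the cyclic subgroup they generate. The number of generators of a non-trivial cyclic $p$-group is divisible by $p-1$, so the number of solutions is congruent to $1$ modulo $p-1$.

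Conversely, let $m=1+(p-1)j\leq p^d$ with $j\geq0$. We may assume $d\geq1$. Then $j\leq|\mathcal L|$. Choose a homogeneous function $\phi$ which is zero on exactly $j$ members of $\mathcal L$, and is a non-zero linear functional on each of the others. It has $m$ zeros, so the group in Theorem \ref{power} has $\dens nG=m/p^d$. Taking $j=|\mathcal L|-1$ gives the values $1-(p-1)p^{-d}$, which are less than $1$ and tend to $1$.
\end{proof}

\section{Profinite groups}\label{arbit}
We first record a supply of groups in which the non-solutions are confined to one direction. Lemma \ref{fullcoset} allows us to make one of them have infinite order.

\begin{prop}\label{rare}
Suppose $p^2$ divides $n$. Let $A=\F_p^d$ and let $c\in A$ be non-zero. There exist a pro-$p$ group $K$ of derived length at most $p+2$, a surjective homomorphism $\pi:K\ra A$, and an element $y\in\pi^{-1}(c)$, such that
\begin{enumerate}
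\item $x^n=1$ whenever $\pi(x)\notin\gen c$;
\item $y^n\neq1$, and if $p^3$ divides $n$, then $y$ has infinite order.
\end{enumerate}
\end{prop}

\begin{proof}
We use Theorem \ref{power} with exponent $p^2$. The groups it provides have derived length at most $p+1$.

If $p^3$ does not divide $n$, choose $\phi$ to be non-zero exactly on $\gen c\setminus\{0\}$. Let $K$ be the resulting finite group, and let $y$ be any element of $\pi^{-1}(c)$.

Now suppose $p^3$ divides $n$. This time choose $\phi$ to vanish exactly on $\gen c$. Let $Q$ be the direct product of the resulting group with a cyclic group of order $p^2$. Extend $\pi$ trivially over the second factor. We still have $g^{p^2}=z^{\phi(\pi(g))}$, and hence $g^{p^3}=1$, for all $g\in Q$. Define a $Q$-module
\begin{equation}\label{lattice}
V=\Z[Q]\big/(1+z+\dots+z^{p-1})\Z[Q].
\end{equation}
It is a direct sum of free abelian groups of rank $p-1$, indexed by $Q/\gen z$, and $Q$ permutes the summands by left multiplication. Let $V_p=\Z_p\otimes V$, where $\Z_p$ denotes the $p$-adic integers. Set $K=V_p\rtimes Q$, and extend $\pi$ trivially over $V_p$.

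A vector of $V_p$ fixed by $z$ is killed by $p$, so it is zero. If $\pi(g)\notin\gen c$, then $z$ is a power of $g$, so $g$ fixes no non-zero vector either. Lemma \ref{fullcoset} now gives (1).

For (2), choose $g\in Q$ with $\pi(g)=c$ whose second coordinate generates the cyclic factor. Since $\phi(c)=0$, it has order $p^2$, and its second coordinate shows that $\gen g\cap\gen z=1$. Thus $\gen g$ permutes the summands of $V$ freely. If $v$ is a non-zero vector in one summand, then $w=\sum_{j=0}^{p^2-1}g^j(v)$ is non-zero. The element $y=(v,g)$ satisfies $y^{p^2}=(w,1)$, so it has infinite order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{profinite}]
The fractions in Corollary \ref{finite} are dense in $[0,1]$. So we can choose such fractions $\alpha_i<1$ inductively, with
\[
\alpha<\alpha_1\cdots\alpha_i<\alpha+1/i\quad\text{for all }i.
\]
Let $G_i$ be the finite $p$-group with $\dens n{G_i}=\alpha_i$ constructed in the proof of that corollary. The derived lengths of the $G_i$ are bounded in terms of $n$. By Observation \ref{product}, $G=\prod G_i$ satisfies (1).

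For (2), let $K_d$ be a group given by Proposition \ref{rare} for $A=\F_p^d$. It has an element of infinite order, and $\dens n{K_d}\geq1-p^{1-d}$. By Observation \ref{product}, the group $G=\prod_{d\geq d_0}K_d$ has the required properties when $d_0$ is large.
\end{proof}

\section{Groups with two generators}\label{fg}
The groups above need many generators. We will find room for these inside open subgroups of a two-generator group. The link is a crystallographic group, which supplies arbitrarily large finite quotients in which a fixed proportion of the elements have order $\ell$.

Let $n=\ell n'$ be as in Theorem \ref{twogen}, and let $\zeta$ be a primitive $\ell$th root of unity. The group $\Z[\zeta]\rtimes\gen\zeta$ is the one used in \cite{D} to realise the density $(\ell-1)/\ell$. We use its completion
\[
\G=T\rtimes\gen\zeta,\quad\text{where }T=\Z_p\otimes\Z[\zeta].
\]
It is generated by $1\in T$ and $\zeta$. By Lemma \ref{fullcoset}, every element of $\G\setminus T$ has order $\ell$.

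\begin{notation}
Let $\Phi$ be the free profinite group of rank two, and fix a surjection $\rho:\Phi\ra\G$. Set $\Lambda_i=\rho^{-1}(p^iT)$ for $i\geq0$. This is an open normal subgroup of index $\ell r_i$, where $r_i=p^{i(\ell-1)}$. Let $A_i$ be its maximal elementary abelian $p$-quotient, and let $[h]\in A_i$ denote the image of $h\in\Lambda_i$. Conjugation defines an action of $\Phi/\Lambda_i$ on $A_i$. Finally, let $Y=\Phi\setminus\Lambda_0$.
\end{notation}

The set $Y$ is open and has measure $(\ell-1)/\ell$. If $x\in Y$, then $x^\ell\in\Lambda_i$ for every $i$. We show that the classes $[x^\ell]$ are spread very thinly.

\begin{lem}\label{spread}
For every $i$ and every $a\in A_i$,
\[
\mu\{x\in Y\;|\;[x^\ell]=a\}\leq p^{-r_i}.
\]
\end{lem}

\begin{proof}
Fix $g\in Y$. The subgroup $\Lambda^+=\Lambda_i\gen g$ contains $\Lambda_i$ with index $\ell$. Let $N$ be the endomorphism of $A_i$ obtained by summing the actions of the $\ell$ elements of $\Lambda^+/\Lambda_i$. For $h\in\Lambda_i$, we have
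\begin{equation}\label{affine}
[(hg)^\ell]=N[h]+[g^\ell].
\end{equation}

Now $\Lambda^+$ has index $r_i$ in $\Phi$, so it is free of rank $r_i+1$. Choose a basis, and a member $t$ of it outside $\Lambda_i$. Multiplying the other members by powers of $t$, we obtain a basis $t,y_1,\dots,y_{r_i}$ with every $y_j\in\Lambda_i$. Then \eqref{schreier} projects to a basis of $A_i$. So the vectors $N[y_j]=\sum_{m=0}^{\ell-1}[t^my_jt^{-m}]$ are linearly independent, and $N$ has rank at least $r_i$.

By \eqref{affine}, the proportion of $x\in\Lambda_ig$ with $[x^\ell]=a$ is at most $p^{-r_i}$. The lemma follows, since $Y$ is a union of such cosets.
\end{proof}

\begin{lem}\label{puncture}
Let $O$ be a non-empty open subset of $Y$, and let $\delta>0$. There is a closed normal subgroup $R$ of $\Phi$, contained in $\Lambda_0$, such that
\begin{enumerate}
\item $\Lambda_0/R$ is a pro-$p$ group of derived length at most $p+3$;
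\item some $g\in O$ satisfies $g^n\notin R$, and has infinite order modulo $R$ if $p^3$ divides $n'$;
\item $\mu\{x\in Y\;|\;x^n\notin R\}<\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $i$ so large that $p^{-r_i}<\mu(O)$ and $\ell r_ip^{1-r_i}<\delta$. By Lemma \ref{spread}, there is $g\in O$ for which $c=[g^\ell]\in A_i$ is non-zero. Apply Proposition \ref{rare} to $n'$, $A_i$ and $c$, obtaining $K$, $\pi$ and $y$.

Since $c\neq0$, the image of $g^\ell$ belongs to a basis of the maximal pro-$p$ quotient of $\Lambda_i$ (see Section \ref{free}). Send this basis element to $y$, and send each of the others to a lift in $K$ of its class in $A_i$. This defines a homomorphism $\theta:\Lambda_i\ra K$ with
\[
\theta(g^\ell)=y\quad\text{and}\quad\pi(\theta(h))=[h]\ \text{ for all }h\in\Lambda_i.
\]
Let $R$ be the intersection of the $\Phi$-conjugates of $\ker\theta$. Then $\Lambda_i/R$ embeds in a finite direct power of $K$, and $\Lambda_0/\Lambda_i$ is an abelian $p$-group. This proves (1). Statement (2) holds because $R\subseteq\ker\theta$ and $\theta(g^\ell)=y$.

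Suppose $x\in Y$ and $x^n\notin R$. Then $\theta(fx^\ell f^{-1})^{n'}\neq1$ for some $f\in\Phi$. By Proposition \ref{rare}, $[fx^\ell f^{-1}]\in\gen c$. So $[x^\ell]$ lies in one of the images of $\gen c$ under $\Phi/\Lambda_i$. These images contain at most $\ell r_ip$ vectors in total. By Lemma \ref{spread}, the set of such $x$ has measure at most $\ell r_ip^{1-r_i}<\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twogen}]
Let $O_1,O_2,\dots$ be non-empty open sets forming a base for the topology of $Y$. Let $R_j$ be given by Lemma \ref{puncture} for $O_j$ and $\delta=2^{-j}\epsilon$. Set
\[
R=\ker\rho\cap\bigcap_{j\geq1}R_j\quad\text{and}\quad G=\Phi/R.
\]
Then $G$ has two generators. The open normal subgroup $\Lambda_0/R$ has index $\ell$. It embeds in $T\times\prod\Lambda_0/R_j$, so it is a solvable pro-$p$ group. Further,
\[
\dens nG\geq\mu(Y)-\sum_{j\geq1}\mu\{x\in Y\;|\;x^n\notin R_j\}>\frac{\ell-1}\ell-\epsilon.
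\]

Let $U\subseteq\Phi$ be the preimage of a non-empty open subset of $G$. If $U$ meets $Y$, then it contains some $O_j$. It therefore contains an element $g$ with $g^n\notin R$, which has infinite order modulo $R$ if $p^3$ divides $n'$. If $U$ does not meet $Y$, then $\rho(U)$ is a non-empty open subset of the infinite torsion-free group $T$. In this case $U$ contains an element of infinite order modulo $R$. This proves both remaining assertions.
\end{proof}

\section{Prime exponent}\label{primesec}
An automorphism $\beta$ of a group $H$ is called \emph{$p$-splitting} if $\beta^p=1$ and $h\,\beta(h)\cdots\beta^{p-1}(h)=1$ for all $h\in H$. By \eqref{semidirect}, this says that a whole coset satisfies $x^p=1$. We need the following two results.

\begin{thm}[Khukhro \cite{Kh}]\label{khukhro}
The class of an $r$-generator nilpotent group with a $p$-splitting automorphism is bounded in terms of $r$ and $p$.
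\end{thm}

\begin{thm}[Wilson--Zelmanov \cite{WZ}]\label{engel}
A profinite Engel group is locally nilpotent.
\end{thm}

As in the argument of Mann and Martinez \cite{MM}, the first step is to replace infinitely many relations by finitely many. Let $W$ be the free pro-$p$ group on $\mathbf y,\mathbf a,\mathbf b$, and let $W_0$ be the kernel of the map onto $\Z/p\Z$ which sends $\mathbf y$ to $1$ and $\mathbf a,\mathbf b$ to $0$. For $v\in W$ and elements $y,a,b$ of a pro-$p$ group, write $v(y,a,b)$ for the image of $v$ under the corresponding homomorphism.

\begin{lem}\label{finitetest}
There exist an integer $c$ and elements $v_1,\dots,v_m\in \mathbf yW_0$ with the following property. If $y,a,b$ are elements of a pro-$p$ group and $v_j(y,a,b)^p=1$ for all $j$, then $\gen{a,b}$ is nilpotent of class at most $c$.
\end{lem}

\begin{proof}
Let $R\subseteq W_0$ be the closed normal subgroup of $W$ generated by all $v^p$ with $v\in\mathbf yW_0$. Conjugation by $\mathbf y$ is a $p$-splitting automorphism of the finitely generated group $W_0/R$. Applying Theorem \ref{khukhro} to the images of $W_0$ in the finite quotients of $W/R$, we see that $W_0/R$ is nilpotent, say of class $c$.

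Thus $W/R$ is a pro-$p$ group of finite rank, and so it is finitely presented (see \cite[Chapter 4]{DDMS}). It follows that $R/\overline{R^p[R,W]}$ is finite. Choose $v_1,\dots,v_m\in\mathbf yW_0$ whose $p$th powers span this quotient. These powers generate $R$ as a closed normal subgroup. So a homomorphism which kills them factors through $W/R$, and the lemma follows because $\mathbf a,\mathbf b\in W_0$.
\end{proof}

\begin{lem}\label{preserve}
Let $a,b$ be elements of a pro-$p$ group $G$, and let $v\in\mathbf yW_0$. Then the map $f:G\ra G$ given by $f(y)=v(y,a,b)$ preserves Haar measure.
\end{lem}

\begin{proof}
It suffices to show that $f$ is a bijection when $G$ is finite, and we use induction on $|G|$. If $z$ is central of order $p$, then $f(yz)=f(y)z$, since $v\in\mathbf yW_0$. So $f$ is injective on each coset of $\gen z$. By induction it permutes these cosets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prime}]
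If $p$ does not divide $n$, then $X_n(G)=\{1\}$, so $G$ is finite and there is nothing to prove. Otherwise $X=X_n(G)$ equals $X_p(G)$. Let $c$ and $v_1,\dots,v_m$ be as in Lemma \ref{finitetest}.

Since $X$ is closed, $\mu(X)$ is the infimum of $\mu(XN)$ over the open normal subgroups $N$. As $\mu(X)>0$, we can choose $N$ with $\mu(XN\setminus X)<\mu(XN)/m$. Then for some $t\in X$,
\begin{equation}\label{densecoset}
\mu(tN\setminus X)<\mu(tN)/m.
\end{equation}

Let $a,b\in N$. Since $t^p=1$, each of the maps $y\mapsto v_j(y,a,b)$ sends $tN$ into $tN$. By Lemma \ref{preserve} and \eqref{densecoset}, there exists $y\in tN$ with $v_j(y,a,b)\in X$ for all $j$. So $\gen{a,b}$ has class at most $c$. Thus $N$ is an Engel group. It has a dense finitely generated subgroup, so it is nilpotent by Theorem \ref{engel}.

In particular $G$ has finite rank, and hence is a $p$-adic analytic group \cite[Chapter 8]{DDMS}. The map $x\mapsto x^p$ is analytic. We may therefore cover $X$ by finitely many open coordinate balls, in each of which $X$ is the common zero set of finitely many convergent power series. The zero set of a non-zero convergent power series has measure zero. Since $\mu(X)>0$, all the series vanish identically on one of the balls. That ball lies in $X$, and it contains a coset of an open subgroup.
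\end{proof}

\section{Examples}\label{examples}

\subsection{Fourth powers}
If one only wants to disprove the conjecture for $n=4$, a single direction in Definition \ref{theform} is enough, and the groups are easy to write down. Let $A=\F_2^d$ and fix a non-zero $c\in A$. Let $E$ be generated by a central involution $z$ and involutions $b_v$, for $v\in A$, where $[b_v,b_{v+c}]=z$ and all other pairs commute. This is a central product of $2^{d-1}$ dihedral groups of order $8$. Squaring in $E$ is given by the form
\[
q(u)=\sum_{\{v,v+c\}}u_vu_{v+c}
\]
on $E/\gen z=\F_2^A$. Let $A$ act by translating the subscripts, and set $G_d=E\rtimes A$.

The computation in Lemma \ref{cosetpower} shows that $(e,a)^4\neq1$ exactly when $a=c$ and $\bar e$ has an odd number of non-zero coordinates. Hence $G_d$ has exponent $8$, and
\[
\dens4{G_d}=1-2^{-d-1}.
\]
The first of these groups is dihedral of order $16$. In $\prod_{d\geq1}G_d$, the solutions of $x^4=1$ form a nowhere dense set of measure greater than $1/2$.

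\subsection{Hughes subgroups}
Let $H_n(G)$ be the subgroup generated by $G\setminus X_n(G)$. It is observed in \cite{AS} that the conjecture would bound the index of $H_n(G)$ in a finite group $G$ in terms of $n$, whenever $H_n(G)\neq1$. No such bound exists when $p^2$ divides $n$. Indeed, apply Theorem \ref{power} to the largest power of $p$ dividing $n$, with $\phi$ non-zero on a single line $L$. Then $H_n(G)=\pi^{-1}(L)$ has index $p^{d-1}$.

\subsection{Crystallographic groups}
In the examples of \cite{D} with density $(m-1)/m$, the holonomy has elements of order $m$. We can approach density $1$ with torsion of bounded order. Let $Q$ be given by Theorem \ref{power} with exponent $p^2$ and with $\phi$ vanishing only at $0$. Define $V$ by \eqref{lattice}. The action of $Q$ on $V$ is faithful, so $V\rtimes Q$ is a crystallographic group with holonomy group $Q$. All its finite-order elements satisfy $x^{p^3}=1$. As in Proposition \ref{rare}, no element of $Q\setminus\ker\pi$ has eigenvalue $1$. By \cite[Theorem 1.1]{D}, the finite-order elements have asymptotic density at least $1-p^{-d}$.

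For any $m$, the finite quotient $(V/mV)\rtimes Q$ has an element of order $m$, and satisfies $x^{p^3}=1$ with probability at least $1-p^{-d}$. So no threshold below $1$ for the probability that $x^8=1$ bounds the exponent of a finite group, or even the primes dividing its order.

\subsection{Remaining cases}
Our methods leave the following questions open.
\begin{itemize}
\item Does the conjecture hold for squarefree $n\geq5$? For prime $n$, a positive answer would bound the index of a non-trivial Hughes subgroup.
\item Does it hold for finitely generated profinite groups when $n$ is the square of a prime?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{AS} A.~Abdollahi and M.~Soleimani Malekan, \emph{Profinite groups with many elements of bounded order}, Adv. Group Theory Appl. \textbf{13} (2022), 71--81.

\bibitem{Br} R.~M. Bryant, \emph{Some infinitely based varieties of groups}, J. Austral. Math. Soc. \textbf{16} (1973), 29--32.

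\bibitem{Br2} R.~M. Bryant, \emph{Characteristic subgroups of free groups}, Proceedings of the Second International Conference on the Theory of Groups, Lecture Notes in Math. 372, Springer, 1974.

\bibitem{D} P.~Dani, \emph{The asymptotic density of finite-order elements in virtually nilpotent groups}, J. Algebra \textbf{316} (2007), 54--78.

\bibitem{DJMN} C.~Delizia, U.~Jezernik, P.~Moravec and C.~Nicotera, \emph{Gaps in probabilities of satisfying some commutator-like identities}, Israel J. Math. \textbf{237} (2020), 115--140.

\bibitem{Dix} J.~D. Dixon, \emph{Probabilistic group theory}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{24} (2002), 1--15.

\bibitem{DDMS} J.~D. Dixon, M.~P.~F. du Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem{GG} G.~Goffer and B.~Greenfeld, \emph{Probabilistic Burnside groups}, preprint, 2023.

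\bibitem{Kh} E.~I. Khukhro, \emph{Locally nilpotent groups admitting a splitting automorphism of prime order}, Mat. Sb. \textbf{130} (1986), 120--127.

\bibitem{Kou} E.~I. Khukhro and V.~D. Mazurov (eds.), \emph{Unsolved problems in group theory. The Kourovka Notebook}, arXiv:1401.0300.

\bibitem{KOTVW} S.~Kionke, N.~Otmen, T.~Toti, M.~Vannacci and T.~Weigel, \emph{On probabilistic identities and coset identities in pro-$p$ groups}, preprint, 2025.

\bibitem{Kl} Yu.~G. Kleiman, \emph{On a basis of the product of varieties of groups}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{37} (1973), 95--97.

\bibitem{La1} T.~J. Laffey, \emph{The number of solutions of $x^p=1$ in a finite group}, Math. Proc. Cambridge Philos. Soc. \textbf{80} (1976), 229--231.

\bibitem{La2} T.~J. Laffey, \emph{The number of solutions of $x^3=1$ in a $3$-group}, Math. Z. \textbf{149} (1976), 43--45.

\bibitem{LS} M.~Larsen and A.~Shalev, \emph{A probabilistic Tits alternative and probabilistic identities}, Algebra Number Theory \textbf{10} (2016), 1359--1371.

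\bibitem{LP} L.~L\'evai and L.~Pyber, \emph{Profinite groups with many commuting pairs or involutions}, Arch. Math. (Basel) \textbf{75} (2000), 1--7.

\bibitem{MP} J.~Malestein and A.~Putman, \emph{Simple closed curves, finite covers of surfaces, and power subgroups of $\mathrm{Out}(F_n)$}, Duke Math. J. \textbf{168} (2019), 2701--2726.

\bibitem{MM} A.~Mann and C.~Martinez, \emph{The exponent of finite groups}, Arch. Math. (Basel) \textbf{67} (1996), 8--10.

\bibitem{PV} L.~Putignano and M.~Vannacci, \emph{Comparing word probabilities in finite groups}, arXiv:2610.23100.

\bibitem{RZ} L.~Ribes and P.~Zalesskii, \emph{Profinite groups}, 2nd ed., Springer, 2010.

\bibitem{WZ} J.~S. Wilson and E.~I. Zelmanov, \emph{Identities for Lie algebras of pro-$p$ groups}, J. Pure Appl. Algebra \textbf{81} (1992), 103--109.

\end{thebibliography}

\end{document}
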